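\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\lieh}{\mathfrak h}
\newcommand{\liek}{\mathfrak k}
\newcommand{\liea}{\mathfrak a}
\newcommand{\liep}{\mathfrak p}
\newcommand{\LL}{\mathcal L}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title[Non biautomaticity of higher rank lattices]{Non biautomaticity of uniform lattices in higher rank semi-simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no uniform irreducible lattice of a real semi-simple Lie group with finite center and real rank at least two is biautomatic. In particular, some closed non-positively curved manifolds have a fundamental group which is not biautomatic.
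\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $\Gamma$ be a group and let $\mathcal A$ be a finite alphabet mapping onto a symmetric generating set of $\Gamma$. For a word $w$ over $\mathcal A$ we write $|w|$ for its length, $\overline w\in\Gamma$ for its value, and $w(t)\in\Gamma$ for the value of its prefix of length $t$, with $w(t)=\overline w$ when $t\geq |w|$. The group $\Gamma$ is \emph{biautomatic} if there are a language $\LL$ recognized by a finite automaton and a constant $k$ such that:
\begin{enumerate}
\item[(B1)] every element of $\Gamma$ is the value of at least one and at most $k$ words of $\LL$;
\item[(B2)] if $w,w'\in\LL$ and $\overline{w'}=a\,\overline w\,b$, where each of $a,b$ is a generator or the identity, then $a\,w(t)$ and $w'(t)$ are at word distance at most $k$ for every $t$.
\end{enumerate}
The words of $\LL$ are called normal forms. We refer to \cite[Sec.~2.5]{ECHLPT} and \cite{Amrhein} for equivalent definitions; in particular one may require each element to have a single normal form. Biautomaticity is an algorithmic counterpart of non-positive curvature, and it yields solutions to the word and conjugacy problems.

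Hyperbolic groups and finitely generated abelian groups are biautomatic, and the class is closed under direct products \cite{ECHLPT}. It also contains the Artin groups of finite type \cite{Charney}, the fundamental groups of compact non-positively curved cube complexes \cite{NR}, and all Coxeter groups \cite{OP}.

The classical obstructions come from isoperimetric inequalities. This is how Epstein and Thurston excluded $\mathrm{SL}(n,\Z)$ for $n\geq3$ \cite[Ch.~10]{ECHLPT}. Such obstructions cannot apply to a group acting properly and cocompactly on a CAT(0) space, and the first non-biautomatic groups of this kind were found much later by Leary and Minasyan \cite{LM}. Hughes and Valiunas \cite{HV} then gave an example which is a lattice in the product of $\mathrm{PSL}(2,\R)$ with the automorphism group of a tree. In both constructions the space has a tree as a factor, and the groups are not residually finite.

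This article deals with uniform lattices in a semi-simple Lie group $G$. If $G$ has real rank one, these lattices are hyperbolic, hence biautomatic. Uniform lattices in $p$-adic semi-simple groups are biautomatic in every rank, because they act on Euclidean buildings \cite{Sw}. For real groups of higher rank, such as $\mathrm{SL}(3,\R)$ or $\mathrm{SL}(2,\R)\times\mathrm{SL}(2,\R)$, the question dates from the early days of the theory; see \cite{ECHLPT, Farb, GS} for background. As far as we know, it had not been decided for any irreducible uniform lattice. We answer it negatively for all of them.

\subsection{Statement of results}
A lattice in a connected semi-simple Lie group with finite center will be called irreducible if its image in the quotient by the maximal compact normal subgroup is irreducible.

\begin{theorem}\label{t: main}
Let $G$ be a connected real semi-simple Lie group with finite center and real rank at least two, and let $\Gamma\subset G$ be a uniform irreducible lattice. Then $\Gamma$ is not biautomatic.
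\end{theorem}

\begin{remark}
The theorem applies to all finite index subgroups of $\Gamma$. Taking them torsion free, we obtain closed non-positively curved manifolds whose fundamental group is linear and not virtually biautomatic. There are examples in dimension four, covered by $\mathbb H^2\times\mathbb H^2$, and examples with property $(T)$ in dimension five, covered by $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$.
\end{remark}

For lattices which may be reducible we obtain the following classification.

\begin{theorem}\label{t: classification}
Let $\Gamma$ be a uniform lattice in a connected real semi-simple Lie group with trivial center and no compact factor. Then $\Gamma$ is virtually biautomatic if and only if it is virtually a direct product of uniform lattices in simple Lie groups of real rank one.
\end{theorem}

\begin{remark}
We use (B2) on both sides. Our argument does not decide whether the lattices of Theorem \ref{t: main} are automatic, which is the weaker property obtained by imposing (B2) only for $a=1$.
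\end{remark}

\subsection{Outline of the proof}
Our first step resembles the way walls of Weyl chambers are used by Deroin and Hurtado \cite{DH} to prove that higher rank lattices are not left-orderable. They suspend an action of $\Gamma$, which has no regularity, to a space fibering over the homogeneous space of $\Gamma$, and they follow it along a \emph{singular} direction of the Cartan flow. The centralizer of such a direction carries flow lines to parallel flow lines. Once the fibers are under control, what is seen along the flow cannot change under this motion, and this forces additional invariance. Centralizers of singular elements play a related role in \cite{BFH}.

We follow normal forms along a singular direction. The control of the fibers, which in \cite{DH} comes from contraction along leaves, is provided here by (B2).

\subsubsection{The suspension of the normal forms}
Let $X=\Gamma\backslash G$ and let $a_s$ be a singular one-parameter subgroup. To a point $x\in X$ and a time $T$ we attach the normal form joining the ends of the orbit segment from $x$ to $xa_T$. If we move $x$ by a bounded element of the centralizer of $a_s$, both ends move by a bounded amount, and so does the normal form. The centralizer acts on $X$ with a spectral gap, so the length and the position of this normal form have fluctuations of order one, however large $T$ is. We deduce that normal forms follow typical singular geodesics at constant speed and at bounded mean distance.

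This concentration resembles the tightness found by Benjamini and Maillard \cite{BM} for first passage percolation on the product of a rooted tree with a line. It should be contrasted with the central limit theorem of Calegari and Fujiwara \cite{CF} for combings of hyperbolic groups.

\subsubsection{From typical words to all loops}
We then fix a state of the automaton that typical normal forms visit often, and we insert an arbitrary loop at this state between a typical past and a typical future. If the loop did not travel at the same speed as the typical words, the place of insertion could be read off from the resulting word. This would produce more words than there are elements of $\Gamma$ available to be their values. Hence every loop travels at the same speed.

\subsubsection{The contradiction}
In a suitable linear representation, the logarithm of the spectral radius of a loop is therefore exactly proportional to its number of letters. We exclude this by a cross-ratio computation, of the kind used by Benoist \cite{Benoist} to prove that length spectra are not arithmetic. Rationality properties of translation lengths are also the obstruction in \cite{HV}, where they are exploited by other means.

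\subsubsection{Organization of the article}
Section \ref{s: reduction} reduces both theorems to the case of a group with trivial center and no compact factor. Sections \ref{s: Lie} and \ref{s: automata} collect what we need from Lie theory and from the theory of automata. The three steps above are carried out in Sections \ref{s: suspension}, \ref{s: loops} and \ref{s: contradiction}.

\section{Reduction to the case of trivial center}\label{s: reduction}

Suppose that $\Gamma$ is biautomatic and that $F$ is a finite normal subgroup. Then the same language, evaluated in $\Gamma/F$, satisfies (B1) and (B2) with a larger constant. For (B2), note that two elements in the same coset of $F$ are at bounded word distance. The quotient of $G$ by its maximal compact normal subgroup has trivial center, no compact factor, and the same real rank, and $\Gamma$ maps to it with finite kernel. It is therefore enough to prove Theorem \ref{t: main} for such groups.

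\begin{proof}[Proof of Theorem \ref{t: classification}, assuming Theorem \ref{t: main}]
A product of hyperbolic groups is biautomatic, which gives one implication. Conversely, we may assume that $\Gamma$ itself is biautomatic. There is a decomposition $G=G_1\times\dots\times G_m$ such that each $\Gamma_i=\Gamma\cap G_i$ is a uniform irreducible lattice of $G_i$ and $\Gamma_1\times\dots\times\Gamma_m$ has finite index in $\Gamma$ \cite[Thm.~5.22]{Rag}. By Gersten and Short \cite{GS}, finite index subgroups of a biautomatic group and centralizers of its finite subsets are biautomatic.

The groups $\Gamma_i$ are finitely generated, and their centers are trivial by the Borel density theorem. So $\Gamma_i$ is the centralizer of a finite subset of $\Gamma_1\times\dots\times\Gamma_m$, and it is biautomatic. Theorem \ref{t: main} implies that $G_i$ has real rank one.
\end{proof}

From now on $G$ has trivial center, no compact factor and real rank $r\geq2$, and $\Gamma\subset G$ is a uniform irreducible lattice.

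\section{Review of Lie theory}\label{s: Lie}

General references for this section are \cite{Knapp} and \cite[Ch.~6]{BQ}.

\subsection{Cartan projection}
Fix a Cartan decomposition $\lieg=\liek\oplus\liep$, a maximal abelian subspace $\liea\subset\liep$, and simple restricted roots $\alpha_1,\dots,\alpha_r$, with closed Weyl chamber $\liea^+$. Let $S=G/K$ be the symmetric space, $o$ its base point and $d$ its distance. The Cartan projection $\kappa:G\to\liea^+$ is defined by $g\in K\exp(\kappa(g))K$. It satisfies $\norm{\kappa(g)}=d(o,go)$ and
\begin{equation}\label{eq: Cartan}
\norm{\kappa(g_1gg_2)-\kappa(g)}\leq\norm{\kappa(g_1)}+\norm{\kappa(g_2)}.
\end{equation}
The set $B_R=\{g\in G:\norm{\kappa(g)}\leq R\}$ is compact and symmetric.

Let $X=\Gamma\backslash G$. We normalize the Haar measure $\vol$ of $G$ so that the induced measure $\mu$ on $X$ is a probability measure. The image in $X$ of a Borel set $E\subset G$ then has measure at most $\vol(E)$.

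\subsection{A singular direction and its centralizer}\label{ss: singular}
Choose $Y\in\liea$ with $\alpha_1(Y)>0$ and $\alpha_j(Y)=0$ for $j\geq2$, and put $a_s=\exp(sY)$. The vector $Y$ is unique up to a positive factor, which will be fixed in Proposition \ref{p: shadowing}. Let $L$ be the centralizer of $Y$. Let $N^+$ and $N^-$ be the unipotent subgroups associated with the roots that are respectively positive and negative on $Y$.

Let $\lieh$ be the subalgebra generated by the root spaces $\lieg_\beta$ with $\beta\neq0$ and $\beta(Y)=0$. It is the sum of the non-compact simple ideals of the Lie algebra of $L$. It is non-zero because $r\geq2$, it is stable under the Cartan involution, and it is generated by $\lieh\cap\liep$. The corresponding connected subgroup $H\subset L$ is closed and non-amenable. Put
\[
\liep_0=\{V\in\liep:[V,\lieh]=0\},\qquad S_0=\exp(\liep_0)\,o .
\]
Then $S_0$ is a totally geodesic subspace of $S$ containing the geodesic $s\mapsto a_so$. The elements of $\exp(\liep_0)$ preserve $S_0$ and commute with $H$.

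\begin{lemma}\label{l: hyperbolic}
The space $S_0$ is Gromov hyperbolic.
\end{lemma}

\begin{proof}
The algebra $\lieh$ contains the coroots of $\alpha_2,\dots,\alpha_r$, which together with $Y$ span $\liea$. If $V\in\liep_0$ commutes with $Y$, it therefore commutes with $\liea$, so $V\in\liea$. As $V$ commutes with $\lieg_{\alpha_j}$ for $j\geq2$, we get $V\in\R Y$. Thus $S_0$ is a non-positively curved symmetric space of rank one. It is either a line or negatively curved.
\end{proof}

\subsection{Volume estimates}
Let $h=\sum_{\alpha>0}\dim(\lieg_\alpha)\,\alpha(Y)$.

\begin{lemma}\label{l: volume}
For every $R>0$ there is $C_R$ such that for all $s\geq0$:
\begin{enumerate}
\item at most $C_Re^{hs}$ elements $\gamma\in\Gamma$ satisfy $\norm{\kappa(\gamma)-sY}\leq R$;
\item for every $g\in G$, we have $\vol\{y\in B_R: ya_s\in gB_R\}\leq C_Re^{-hs}$.
\end{enumerate}
\end{lemma}

\begin{proof}
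In the $KAK$ decomposition, the Haar measure has density proportional to $\prod_{\alpha>0}\sinh(\alpha(Z))^{\dim\lieg_\alpha}$ on $\liea^+$. So if $Z\in\liea^+$ is at bounded distance from $sY$, the set of elements whose Cartan projection lies in a ball of fixed radius around $Z$ has volume comparable to $e^{hs}$. Statement (1) follows, since the $\Gamma$-translates of a small neighborhood of the identity are disjoint.

Let $E$ be the set in (2), and assume it is non-empty. Then $\norm{\kappa(g)-sY}\leq2R$. The set $B_1gB_1$ contains every $g'$ with $\norm{\kappa(g')-\kappa(g)}\leq1$, so its volume is at least a constant times $e^{hs}$. For $g'=b_1gb_2\in B_1gB_1$ we have $b_1E\subset B_{R+1}\cap g'B_{R+1}a_{-s}$. Hence
\[
\vol(E)\vol(B_1gB_1)\leq\int_G\vol(B_{R+1}\cap g'B_{R+1}a_{-s})\,dg'=\vol(B_{R+1})^2. \qedhere
\]
\end{proof}

\subsection{A proximal representation}
By a theorem of Tits (see \cite[Lemma 6.32]{BQ}), there is an irreducible real representation $\rho:G\to\mathrm{GL}(\mathcal V)$ whose highest restricted weight $\chi$ is a positive multiple of the fundamental weight of $\alpha_1$, and whose highest weight space is a line. Every other weight has the form $\chi-\alpha_1-\sum_j n_j\alpha_j$ with $n_j\geq0$.

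We choose a scalar product on $\mathcal V$ for which $\rho(K)$ is orthogonal and $\rho(\exp\liep)$ is symmetric. Let $\xi$ be a unit highest weight vector, $P$ the orthogonal projection onto $\R\xi$, and $c=\chi(Y)$. Then
\begin{equation}\label{eq: proximal}
\norm{\rho(a_s)}=e^{cs}\quad(s\geq0),\qquad \lim_{s\to+\infty}e^{-cs}\rho(a_s)=P .
\end{equation}
In particular, for $g\in G$ and $s,s'\geq0$,
\begin{equation}\label{eq: coefficient}
e^{c(s+s')}|\langle\rho(g)\xi,\xi\rangle|\leq\norm{\rho(a_sga_{s'})}\leq e^{c(s+s')}\norm{\rho(g)}.
\end{equation}

\begin{lemma}\label{l: transversality}
The following hold.
\begin{enumerate}
\item For every non-zero linear form $\varphi$ on $\mathcal V$, the set $\{y\in G:\varphi(\rho(y)\xi)=0\}$ has volume zero. For every non-zero $\zeta\in\mathcal V$, so does $\{y\in G:\langle\rho(y)^{-1}\zeta,\xi\rangle=0\}$.
\item For all $R,\delta>0$ there is $\eta>0$ such that, for every non-zero $A\in\mathrm{End}(\mathcal V)$, the set of $(y,y')\in B_R\times B_R$ with
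\[
|\langle\rho(y)^{-1}A\rho(y')\xi,\xi\rangle|<\eta\norm A
\]
has volume at most $\delta$.
\item If $g$ ranges over a compact subset of $\{g\in G:\langle\rho(g)\xi,\xi\rangle\neq0\}$, then $\norm{\kappa(a_sga_{s'})-(s+s')Y}$ is bounded, uniformly in $s,s'\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions in (1) are analytic on the connected manifold $G$. They are not identically zero, because $\rho$ is irreducible.

By (1) and Fubini's theorem, the matrix coefficient in (2) vanishes on a null set for each $A\neq0$. If (2) failed, there would be operators $A_i\to A$ of norm one and numbers $\eta_i\to0$ for which the corresponding sets have volume greater than $\delta$. The coefficient of $A$ would vanish on the upper limit of these sets, which has volume at least $\delta$. This proves (2).

The stabilizer of $\chi$ in the Weyl group is the Weyl group of $L$. By the Bruhat decomposition, the set $\{g:\langle\rho(g)\xi,\xi\rangle\neq0\}$ is therefore the open cell $N^-LN^+$, which is diffeomorphic to $N^-\times L\times N^+$. So in (3) we have $g=n^-ln^+$ with bounded factors, and
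\[
a_sga_{s'}=(a_sn^-a_{-s})\,a_{s+s'}\,l\,(a_{-s'}n^+a_{s'}).
\]
Both terms in parentheses are bounded, and we conclude by \eqref{eq: Cartan}.
\end{proof}

\subsection{Spectral gap}
We use the strong spectral gap property of irreducible lattices in groups without compact factors; see the introduction of \cite{KS}. It states that there is $p<\infty$ such that every irreducible component of $L^2_0(X)$ has a dense set of vectors whose matrix coefficient lies in $L^p(G)$.

\begin{proposition}\label{p: gap}
There are a compact set $Q$ generating $H$ and a constant $C$ such that every $F\in L^2(X)$ satisfies
\[
\norm{F-\textstyle\int F\,d\mu}_2\leq C\sup_{l\in Q}\norm{F(\,\cdot\,l)-F}_2 .
\]
\end{proposition}

\begin{proof}
By the strong spectral gap, some tensor power of $L^2_0(X)$ is weakly contained in the regular representation of $G$ \cite{CHH}. Its restriction to $H$ is then weakly contained in the regular representation of $H$. If $H$ had almost invariant vectors in $L^2_0(X)$, it would have some in this tensor power, and it would be amenable. The absence of almost invariant vectors is the stated inequality for some compact set $Q$, which we enlarge so that it generates $H$.
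\end{proof}

\section{Some facts about biautomatic structures}\label{s: automata}

We assume for the rest of the article that $\Gamma$ is biautomatic, and we look for a contradiction. Fix a language $\LL$ satisfying (B1) and (B2), and a deterministic finite automaton recognizing it. After deleting useless states, every state lies on an accepted path. Let $\nu$ be the number of states.

By a \emph{path} we mean a directed edge path in the automaton, between any two states. We use for paths the notation $|u|$, $\overline u$, $u(t)$ of their labels. A \emph{loop} at a state $q$ is a non-empty path from $q$ to $q$. The word length of $\gamma\in\Gamma$ is denoted by $|\gamma|_{\mathcal A}$. The next lemma is standard.

\begin{lemma}\label{l: words}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item Let $w,w'\in\LL$ with $\overline{w'}=g\,\overline w\,g'$. Then $\big||w|-|w'|\big|$, and the word distance between $g\,w(t)$ and $w'(t)$ for any $t$, are at most $C(1+|g|_{\mathcal A}+|g'|_{\mathcal A})$.
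\item If $u$ is a path and $w\in\LL$ has the same value, then $\big||u|-|w|\big|\leq C$. Moreover $|u|\leq C(1+|\overline u|_{\mathcal A})$.
\item At most $C$ paths have a given value.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it suffices to treat the case where each of $g,g'$ is a generator or the identity. The bound on the distance is then (B2). For $t\geq|w|$, the element $w'(t)$ is within distance $k$ of $g\overline w$. If $w'$ were much longer than $w$, there would be two times at which $w'$ has the same state and the same value. Repeating the loop between them would give infinitely many normal forms of $\overline{w'}$, contrary to (B1). Exchanging $w$ and $w'$ gives the other inequality.

Every path $u$ extends to an accepted path $u_1uu_2$, where $u_1,u_2$ have length at most $\nu$ and depend only on the end states of $u$. Together with (B1), this proves (3). Together with (1), it proves the first part of (2). The second part follows by using (1) to compare $w$ with a normal form of the identity.
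\end{proof}

The orbit map $\Gamma\to S$ is a quasi-isometry. Applying (2) to subwords, we see that normal forms trace quasi-geodesics in $S$, with uniform constants.

\section{The suspension of the normal forms}\label{s: suspension}

\subsection{Construction}
Using a relatively compact Borel fundamental domain, choose a Borel map $p\mapsto[p]$ from $G$ to $\Gamma$ such that $[\gamma p]=\gamma[p]$ and $d(po,[p]o)$ is bounded. Choose also one normal form for each element of $\Gamma$. For $p,p'\in G$, let $w_{p,p'}$ be the chosen normal form of $[p]^{-1}[p']$, and put
\[
\sigma_{p,p'}(t)=[p]\,w_{p,p'}(t)\,o\in S .
\]
This is a uniform quasi-geodesic from a point near $po$ to a point near $p'o$, and $\sigma_{\gamma p,\gamma p'}=\gamma\sigma_{p,p'}$. For $x=\Gamma p\in X$, a real number $T\geq0$ and an integer $t\geq0$, we may therefore define
\[
n_T(x)=|w_{p,pa_T}|,\qquad z_{T,t}(x)=p^{-1}\sigma_{p,pa_T}(t)\in S .
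\]
These are bounded Borel functions on $X$.

If $l\in Q$, then $pla_T=pa_Tl$. So replacing $p$ by $pl$ moves both $po$ and $pa_To$ by the distance $d(o,lo)$. By Lemma \ref{l: words}(1), there is a constant $M$, independent of $T$ and $t$, such that
\begin{equation}\label{eq: sliding}
|n_T(xl)-n_T(x)|\leq M,\qquad d\big(l\,z_{T,t}(xl),\,z_{T,t}(x)\big)\leq M
\end{equation}
for all $x\in X$ and $l\in Q$.

\subsection{Almost equivariant maps}

\begin{lemma}\label{l: concentration}
For every $M$ there is $D$ with the following property. Let $z:X\to S$ be a bounded Borel map such that $d(l\,z(xl),z(x))\leq M$ for all $x\in X$ and $l\in Q$. Then there is a point $b\in S_0$ with $\norm{d(z(\cdot),b)}_2\leq D$.
\end{lemma}

\begin{proof}
Choose $b\in S_0$ minimizing $\int d(z(x),b)\,d\mu(x)$. Composing $z$ with an element of $\exp(\liep_0)$ preserves the hypothesis, so we may assume that $b=o$. Put $F(x)=d(z(x),o)$. We have $|F(xl)-F(x)|\leq M+d(o,lo)$ for $l\in Q$. By Proposition \ref{p: gap}, the variance of $F$ is bounded in terms of $M$. It remains to bound its mean.

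Suppose that there are maps $z_i$ as above with $\int F_i\,d\mu\to\infty$. Since the variances are bounded, $F_i\to\infty$ in measure. Let $\Sigma$ be the unit sphere of $\liep$, and write $z_i(x)=\exp(F_i(x)\theta_i(x))o$ with $\theta_i(x)\in\Sigma$. We identify $\Sigma$ with the visual boundary of $S$, on which $G$ acts continuously.

Let $l\in Q$. The point $l\,z_i(xl)$ lies on the ray from $lo$ to $l\theta_i(xl)$, so it is within $d(o,lo)$ of the ray from $o$ to $l\theta_i(xl)$. It is also within $M$ of $z_i(x)$. Since $S$ has non-positive curvature, the angle between $l\theta_i(xl)$ and $\theta_i(x)$ is $O(1/F_i(x))$. Hence
\begin{equation}\label{eq: directions}
\sup_{l\in Q}\int\norm{l\theta_i(xl)-\theta_i(x)}^2d\mu(x)\longrightarrow0 .
\end{equation}
After passing to a subsequence, the laws of the $\theta_i$ converge to a probability measure $\lambda$ on $\Sigma$. By \eqref{eq: directions} it is invariant under $Q$, hence under $H$.

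We claim that $\lambda$ is carried by $\Sigma\cap\liep_0$. This is a form of Furstenberg's lemma on invariant measures on projective spaces. Let $V\in\lieh\cap\liep$. Each $G$-orbit in $\Sigma$ is a flag manifold, and it embeds equivariantly in a Grassmannian of $\lieg$. As $\mathrm{ad}\,V$ is diagonalizable over $\R$, every orbit of the flow $\exp(tV)$ on $\Sigma$ converges when $t\to+\infty$. By Poincar\'e recurrence, $\lambda$-almost every $\theta$ is fixed by this flow. This means that $V$ lies in the sum of the non-negative eigenspaces of $\mathrm{ad}\,\theta$. Applying the Cartan involution, $V$ also lies in the sum of the non-positive ones, so $[\theta,V]=0$. Letting $V$ run through a basis of $\lieh\cap\liep$, which generates $\lieh$, proves the claim.

Thus the distance from $\theta_i$ to $\Sigma\cap\liep_0$ tends to zero in measure. The group $H$ fixes $\Sigma\cap\liep_0$ pointwise, so \eqref{eq: directions} gives
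\[
\sup_{l\in Q}\norm{\theta_i(\,\cdot\,l)-\theta_i}_2\longrightarrow0 .
\]
We apply Proposition \ref{p: gap} to the coordinates of $\theta_i$ and find that $\norm{\theta_i-\int\theta_i\,d\mu}_2\to0$. Consequently there are unit vectors $V_i\in\liep_0$ with $\norm{\theta_i-V_i}_2\to0$. By the first variation formula, the right derivative at $\tau=0$ of
\[
\tau\longmapsto\int d\big(z_i(x),\exp(\tau V_i)o\big)\,d\mu(x)
\]
equals $\mu\{F_i=0\}-\int_{\{F_i>0\}}\langle\theta_i,V_i\rangle\,d\mu$. This tends to $-1$, which contradicts the minimizing property of $o$.
\end{proof}

\subsection{Shadowing at constant speed}

\begin{proposition}\label{p: shadowing}
After multiplying $Y$ by a positive constant, there is $D>0$ such that, for all $T\geq0$ and all integers $0\leq t\leq T$,
\[
\norm{n_T-T}_2\leq D,\qquad\norm{d(z_{T,t}(\cdot),a_to)}_2\leq D .
\]
\end{proposition}

\begin{proof}
In this proof $O(1)$ denotes a quantity bounded independently of $T$, $t$ and $s$. Put $m(T)=\int n_T\,d\mu$. By \eqref{eq: sliding}, Proposition \ref{p: gap} and Lemma \ref{l: concentration}, there are a constant $D_0>0$ and points $b_T(t)\in S_0$ with
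\begin{equation}\label{eq: D0}
\norm{n_T-m(T)}_2\leq D_0,\qquad\norm{d(z_{T,t}(\cdot),b_T(t))}_2\leq D_0 .
\end{equation}
Each inequality of the form $|n_T(xa_s)-m(T)|\leq3D_0$ or $d(z_{T,t}(x),b_T(t))\leq3D_0$ fails on a set of measure at most $1/9$. So any four of them hold simultaneously at some point $x$.

Let $0\leq t\leq t'\leq m(T)$ be integers. Choose $x$ at which $n_T$, $z_{T,t}$ and $z_{T,t'}$ are within $3D_0$ of $m(T)$, $b_T(t)$ and $b_T(t')$. The sequence $t\mapsto z_{T,t}(x)$, for $0\leq t\leq n_T(x)$, is a uniform quasi-geodesic from near $o$ to near $a_To$. It follows that $t\mapsto b_T(t)$, for $0\leq t\leq m(T)$, is also a uniform quasi-geodesic with endpoints within $O(1)$ of $o$ and $a_To$. It lies in $S_0$. By Lemma \ref{l: hyperbolic} and the Morse lemma, its image is at Hausdorff distance at most $C_1$ from $\{a_so:0\leq s\leq T\}$, where $C_1$ does not depend on $T$.

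Now let $t\in[0,m(T)]$ and $s\in[0,T]$ satisfy $d(b_T(t),a_so)\leq C_1$. Choose $x=\Gamma p$ at which $z_{T,t}(x)$, $n_T(x)$, $n_s(x)$ and $n_{T-s}(xa_s)$ are within $3D_0$ of $b_T(t)$, $m(T)$, $m(s)$ and $m(T-s)$. Cut the accepted path of $w_{p,pa_T}$ at the time $\min(t,n_T(x))=t+O(1)$. The corresponding point of $\sigma_{p,pa_T}$ is within $O(1)$ of $pa_so$. By Lemma \ref{l: words}(1) and (2), the two pieces have lengths $n_s(x)+O(1)$ and $n_{T-s}(xa_s)+O(1)$. Therefore
\begin{equation}\label{eq: additive}
t=m(s)+O(1),\qquad m(T)=m(s)+m(T-s)+O(1).
\end{equation}

Every $s\in[0,T]$ occurs for some $t$, so the second relation holds for all $0\leq s\leq T$. Since $m$ is locally bounded, this implies $m(T)=\psi T+O(1)$ for some $\psi$. We have $\psi>0$, because $d(o,a_To)$ is at most a constant times $n_T+1$. We rescale $Y$ so that $\psi=1$, and the first estimate follows from \eqref{eq: D0}.

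Every integer $t\in[0,m(T)]$ also occurs for some $s$, and \eqref{eq: additive} now gives $s=t+O(1)$. So $d(b_T(t),a_to)=O(1)$, which proves the second estimate for $t\leq m(T)$. The remaining integers $t\leq T$ are within $O(1)$ of $m(T)$, and $t\mapsto z_{T,t}(x)$ is uniformly Lipschitz. So the estimate holds for them too.
\end{proof}

\section{From typical words to all loops}\label{s: loops}

We keep the normalization of $Y$ and the constant $D$ given by Proposition \ref{p: shadowing}, and we put $B=B_{100D}$.

\subsection{A recurrent state}
Let $n$ be a large integer. For $x=\Gamma p$, write $w_x=w_{p,pa_{4n}}$. For integers $0\leq t\leq3n$ define
\[
y_t(x)=\big([p]\,w_x(t)\big)^{-1}pa_t\in G .
\]
This element depends only on $x$, $t$ and $n$. It is a lift of $xa_t$ to $G$, so for every Borel set $E\subset G$,
\begin{equation}\label{eq: density}
\mu\{x:y_t(x)\in E\}\leq\vol(E).
\end{equation}
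The piece of $w_x$ between times $t\leq t'$ has value
\begin{equation}\label{eq: piece}
w_x(t)^{-1}w_x(t')=y_t(x)\,a_{t'-t}\,y_{t'}(x)^{-1}.
\end{equation}

A time $t\in[0,3n]$ is \emph{good} for $x$ if $y_t(x)\in B$, and \emph{bad} otherwise. Since $\norm{\kappa(y_t(x))}=d(z_{4n,t}(x),a_to)$, each time is bad with probability at most $10^{-4}$. A time $t\in[n,2n]$ is \emph{very good} for $x$ if, for every $0\leq j\leq n$, at least three quarters of the integers in each of the intervals $[t-j,t]$ and $[t,t+j]$ are good. A very good time is in particular good.

\begin{lemma}\label{l: state}
There are a state $q$, a number $\varepsilon>0$ and an infinite set $\mathcal N$ of integers with the following property. For each $n\in\mathcal N$ there are a time $t_n\in[n,2n]$ and a Borel set $A_n\subset X$ with $\mu(A_n)\geq\varepsilon$, such that for every $x\in A_n$:
\begin{enumerate}
\item $|w_x|\geq3n$, the time $t_n$ is very good, and $w_x$ is in the state $q$ at time $t_n$;
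\item there are good times $t^-\leq t_n-\varepsilon n$ and $t^+\geq t_n+\varepsilon n$ at which $w_x$ is in the state $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$, and consider the times $t$ such that more than a quarter of some interval $[t,t+j]$ is bad. Choosing such intervals greedily from left to right, we cover these times by disjoint intervals of this kind. So their number is at most four times the number of bad times. The same holds for the intervals $[t-j,t]$. The expected number of times in $[n,2n]$ which are not very good is thus at most $8(3n+1)10^{-4}\leq n/100$. Moreover, $|w_x|\geq3n$ with probability tending to one, by Proposition \ref{p: shadowing}.

Hence, for large $n$, on a set of measure at least $1/2$ we have $|w_x|\geq3n$ and there are at least $n/2$ very good times. So there is a state $q$ such that, on a set of measure at least $1/(2\nu)$, the word $w_x$ has length at least $3n$ and is in the state $q$ at no fewer than $n/(2\nu)$ very good times. For each such $x$, discard the first and the last $\lceil n/(8\nu)\rceil$ of these times. At least $n/(4\nu)-2$ of them remain. By Fubini's theorem, for large $n$ some time $t_n$ is among the remaining ones on a set $A_n$ of measure at least $\varepsilon=1/(16\nu^2)$. The discarded times provide $t^-$ and $t^+$. Finally, one state $q$ occurs for infinitely many $n$.
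\end{proof}

\subsection{The fundamental lemma: all loops have the same speed}
For a path $u$, define its \emph{discrepancy} by
\[
\Delta(u)=\log\norm{\rho(\overline u)}-c\,|u| .
\]

\begin{lemma}\label{l: fundamental}
The discrepancy is bounded on the set of loops at $q$.
\end{lemma}

\begin{proof}
Let $C_B=\max_{b\in B}\log\norm{\rho(b)}$. Let $\eta\in(0,1)$ be given by Lemma \ref{l: transversality}(2) for the set $B$ and $\delta=\varepsilon^2/2$. We suppose that a loop $v$ at $q$ satisfies
\begin{equation}\label{eq: large}
|\Delta(v)|>6C_B+|\log\eta|,
\end{equation}
and we reach a contradiction by taking $n\in\mathcal N$ large. We write $t=t_n$.

\medskip
\noindent\emph{Step 1: inserting the loop.}
Say that a pair $(x,x')\in A_n\times A_n$ is \emph{transverse} if the element
\[
g=g(x,x')=y_t(x)^{-1}\,\overline v\,y_t(x')
\]
satisfies $|\langle\rho(g)\xi,\xi\rangle|\geq\eta\norm{\rho(\overline v)}$. By \eqref{eq: density} and the choice of $\eta$, the transverse pairs have measure at least $\varepsilon^2/2$.

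Say that $(x,x',s,s')$ is \emph{admissible} if $(x,x')$ is transverse, $s$ and $s'$ are integers in $[0,n]$, the time $t-s$ is good for $x$, and the time $t+s'$ is good for $x'$. Since $t$ is very good for both points, each transverse pair belongs to at least $n^2/2$ admissible quadruples.

Given an admissible quadruple, let $u$ be the piece of the accepted path of $w_x$ between times $t-s$ and $t$. Let $u'$ be the piece of the accepted path of $w_{x'}$ between times $t$ and $t+s'$. The path $u$ ends at $q$ and the path $u'$ starts at $q$, so
\[
W=W(x,x',s,s')=u\,v\,u'
\]
is a path, of length $s+|v|+s'$. By \eqref{eq: piece}, its prefixes have the values
\begin{align}
W(j)&=y_{t-s}(x)\,a_j\,y_{t-s+j}(x)^{-1} &&(0\leq j\leq s),\label{eq: before}\\
W(s+|v|+i)&=y_{t-s}(x)\,a_s\,g\,a_i\,y_{t+i}(x')^{-1} &&(0\leq i\leq s').\label{eq: after}
\end{align}
Let $\mathcal W_m$ be the set of paths obtained in this way with $s+s'=m$.

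\medskip
\noindent\emph{Step 2: there are few paths.}
The element $g$ lies in a compact subset of $\{g:\langle\rho(g)\xi,\xi\rangle\neq0\}$ which depends on $v$ but not on $n$. By \eqref{eq: after} with $i=s'$, Lemma \ref{l: transversality}(3) and \eqref{eq: Cartan}, there is a constant $R_v$ such that $\norm{\kappa(\overline W)-mY}\leq R_v$ for all $W\in\mathcal W_m$. Lemmas \ref{l: volume}(1) and \ref{l: words}(3) then give
\begin{equation}\label{eq: few}
\#\mathcal W_m\leq C_v\,e^{hm},
\end{equation}
with $C_v$ independent of $m$ and $n$.

\medskip
\noindent\emph{Step 3: the path determines the place of insertion.}
Let $\Delta_W(j)=\log\norm{\rho(W(j))}-cj$, a function which depends only on $W$. By \eqref{eq: before} and \eqref{eq: proximal},
\begin{equation}\label{eq: level 0}
|\Delta_W(j)|\leq2C_B\quad\text{if $0\leq j\leq s$ and $t-s+j$ is good for $x$.}
\end{equation}
By \eqref{eq: coefficient} and transversality,
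\[
\log\eta\leq\log\norm{\rho(a_sga_i)}-c(s+i)-\log\norm{\rho(\overline v)}\leq2C_B .
\]
So \eqref{eq: after} gives
\begin{equation}\label{eq: level 1}
\big|\Delta_W(s+|v|+i)-\Delta(v)\big|\leq4C_B+|\log\eta|
\end{equation}
if $0\leq i\leq s'$ and $t+i$ is good for $x'$.

Suppose that one path $W$ comes from two admissible quadruples, whose third entries satisfy $s_1+|v|\leq s_2$. Consider the interval $J=[s_1+|v|,s_2]$. In the first decomposition of $W$, it corresponds to an interval of times starting at $t$. As $t$ is very good, \eqref{eq: level 1} shows that $\Delta_W$ is within $4C_B+|\log\eta|$ of $\Delta(v)$ on at least three quarters of $J$. In the second decomposition, $J$ corresponds to an interval of times ending at $t$. So \eqref{eq: level 0} shows that $|\Delta_W|\leq2C_B$ on at least three quarters of $J$. Some integer of $J$ has both properties, which contradicts \eqref{eq: large}. We conclude that at most $|v|$ values of $s$ can give rise to a given path $W$.

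\medskip
\noindent\emph{Step 4: counting.}
Fix $W\in\mathcal W_m$ and $s$. These determine $s'=m-s$ and the paths $u$ and $u'$. If $(x,x',s,s')$ is admissible and gives $W$, then by \eqref{eq: piece}
\[
y_{t-s}(x)\in\{y\in B:ya_s\in\overline uB\},\qquad y_t(x')\in\{y\in B:ya_{s'}\in\overline{u'}B\}.
\]
By \eqref{eq: density} and Lemma \ref{l: volume}(2), these pairs $(x,x')$ form a set of measure at most $Ce^{-hm}$, with $C$ independent of $n$.

We now integrate the number of admissible quadruples over the transverse pairs. Step 1 gives a lower bound, and Steps 2 and 3 give an upper bound:
\[
\frac{\varepsilon^2}{2}\cdot\frac{n^2}{2}\ \leq\ \sum_{m=0}^{2n}\#\mathcal W_m\cdot|v|\cdot Ce^{-hm}\ \leq\ (2n+1)\,|v|\,C\,C_v .
\]
This is false for large $n\in\mathcal N$.
\end{proof}

\section{The contradiction}\label{s: contradiction}

Let $\mathcal M$ be the closure in $\mathrm{End}(\mathcal V)$ of
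\[
\big\{e^{-c|v|}\rho(\overline v):v\text{ a loop at }q\big\}.
\]
Loops can be concatenated, so $\mathcal M$ is a semigroup. By Lemma \ref{l: fundamental}, the norms of its elements are bounded above and bounded away from zero. Applying this to powers, we see that
\begin{equation}\label{eq: radius}
\text{every element of $\mathcal M$ has spectral radius one.}
\end{equation}

For $\zeta\in\mathcal V$ and $\varphi\in\mathcal V^*$, let $\zeta\otimes\varphi$ be the operator $\zeta'\mapsto\varphi(\zeta')\zeta$. Its spectral radius is $|\varphi(\zeta)|$. For $y\in G$ put $\xi_y=\rho(y)\xi$ and $\varphi_y=\langle\rho(y)^{-1}\,\cdot\,,\xi\rangle$.

\begin{lemma}\label{l: rank one}
There is a set $E\subset B$ of positive volume such that, for every $y\in E$, the semigroup $\mathcal M$ contains an element of the form $\xi_y\otimes\varphi$ and an element of the form $\zeta\otimes\varphi_y$.
\end{lemma}

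\begin{proof}
For $n\in\mathcal N$ let $E_n=y_{t_n}(A_n)\subset B$. The map $y_{t_n}$ is Borel and injective, so $E_n$ is a Borel set, and $\vol(E_n)\geq\varepsilon$ by \eqref{eq: density}. The set $E$ of points belonging to infinitely many $E_n$ therefore has volume at least $\varepsilon$.

Let $y=y_{t_n}(x)$ with $x\in A_n$. By Lemma \ref{l: state}(2) and \eqref{eq: piece}, the piece of $w_x$ between $t_n$ and $t^+$ is a loop at $q$ of length $s\geq\varepsilon n$, with value $ya_sb^{-1}$ for some $b\in B$. If $y\in E$, we may let $n$ tend to infinity along a sequence for which $b$ converges. By \eqref{eq: proximal}, $\mathcal M$ then contains $\rho(y)P\rho(b)^{-1}=\xi_y\otimes\varphi_b$ for some $b\in B$. In the same way, the pieces between $t^-$ and $t_n$ give an element $\rho(b')P\rho(y)^{-1}=\xi_{b'}\otimes\varphi_y$ of $\mathcal M$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t: main}]
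We have $\dim\mathcal V\geq2$. By Lemma \ref{l: transversality}(1), the forms $\varphi_y$ with $y\in E$ have no common non-zero vector in their kernels. So two of them, say $\varphi_1$ and $\varphi_2$, are linearly independent. Lemma \ref{l: rank one} provides elements $\pi_j=\zeta_j\otimes\varphi_j$ of $\mathcal M$, for $j=1,2$.

Let $y\in E$, and choose $\pi=\xi_y\otimes\varphi\in\mathcal M$. For $j=1,2$, the operator
\[
\pi\,\pi_1\,\pi_j=\varphi(\zeta_1)\,\varphi_1(\zeta_j)\ \xi_y\otimes\varphi_j
\]
belongs to $\mathcal M$. By \eqref{eq: radius},
\[
|\varphi(\zeta_1)\,\varphi_1(\zeta_1)\,\varphi_1(\xi_y)|=1=|\varphi(\zeta_1)\,\varphi_1(\zeta_2)\,\varphi_2(\xi_y)| .
\]
In particular $\varphi(\zeta_1)$, $\varphi_1(\zeta_1)$ and $\varphi_1(\zeta_2)$ are non-zero. Dividing by $|\varphi(\zeta_1)|$, we find that $\xi_y$ lies in the kernel of one of the two non-zero forms
\[
\varphi_1(\zeta_1)\,\varphi_1\pm\varphi_1(\zeta_2)\,\varphi_2 ,
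\]
which do not depend on $y$. By Lemma \ref{l: transversality}(1), the set $E$ has volume zero. This contradicts Lemma \ref{l: rank one}, so $\Gamma$ is not biautomatic.
\end{proof}

\begin{remark}
Irreducibility and the rank assumption are needed for Proposition \ref{p: gap}, which fails for a product of two surface groups. The last step uses that the field is $\R$. Over a $p$-adic field, the absolute value of a ratio of two linear forms is locally constant away from their kernels, so no contradiction arises. This agrees with the biautomaticity of $p$-adic lattices.
\end{remark}

\end{document}
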